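# Late-time tails of semilinear waves at and below the Strauss exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szpak found the late-time tail of small radial solutions of $\Box\phi=F(\phi)$ in three space dimensions, where $F$ vanishes to order $p>1+\sqrt2$. For the defocusing sign we extend his theorem to the endpoint $p=1+\sqrt2$, without symmetry. There the tail coefficient is not constant: it evolves in logarithmic time by a nonlocal flow on the sphere. For $12/5\le p\le1+\sqrt2$ we classify all small radial solutions of the pure power equation with compactly supported data. Generic solutions have a tail that is independent of the data up to sign. This tail is logarithmically damped at the endpoint and self-similar below it. Above the endpoint we obtain the exact tail for all real $p$, without symmetry.

## 1. Introduction

### Setting

We study real $C^2$ solutions of
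$$\Box\phi=(\partial_t^2-\Delta)\phi=F(\phi),\qquad x\in\mathbb R^3 .$$
The data $(\varphi_0,\varphi_1)\in C^3\times C^2$ are posed at $t=2$ and supported in $|x|\le1$. Translation and scaling reduce any compactly supported data to this case. Write
$$x=r\theta,\quad u=t-r,\quad v=t+r,\quad \beta=p-2>0,\quad p_*=1+\sqrt2,\quad f(z)=|z|^{p-1}z .$$
Then $\phi=0$ for $u\le1$, and $p\beta-1$ has the sign of $p-p_*$.

We assume that $F\in C^2$ and that, for some $k>0$,
$$|F'(z)|\le C|z|^{p-1},\qquad |F(z)-F_0(z)|\le C|z|^{p+k}\qquad(|z|\le1),\tag{H}$$
where $F_0(z)=a_\pm|z|^p$ for $\pm z\ge0$.

The measure $d\omega$ on $S^2$ has total mass one, and $\|\cdot\|_q$ is the norm of $L^q(S^2)$. For a function $c$ on $S^2$, put
$$\mathcal T[c](t,x)=\frac{2^\beta}{(uv)^\beta}\int_{S^2}(t-x\cdot\omega)^{\beta-1}c(\omega)\,d\omega .$$
In particular $\mathcal T[1]=\gamma_p\Pi$, where
$$\gamma_p=\frac{2^{p-3}}{p-2},\qquad \Pi=\frac{u^{-\beta}-v^{-\beta}}r\asymp\frac1{vu^\beta}.$$
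Let $h(u,\theta)$ be the radiation field of the free wave with data $(\varphi_0,\varphi_1)$, that is, the limit of $r$ times that wave as $v\to\infty$. Set
$$c_0(\omega)=\int F_0(h(s,\omega))\,ds .$$

### Known results

Szpak [S] treated radial data $\varepsilon(\varphi_0,\varphi_1)$ with $p>p_*$. For $0<a<p(p-1)/(p+1)$ he proved, in the region $u>\varepsilon^{-a}$, that
$$vu^\beta\big|\phi-\varepsilon^p\mathcal T[c_0]\big|\le C\varepsilon^{p+\ell},\qquad \ell=\min\Big\{p-1-\tfrac{p+1}pa,\ k(1+a),\ a\Big\}.\tag{1}$$
Our shift of the time origin is absorbed in this error. The asymptotics at fixed $x$, for integer $p$, are due to Szpak, Bizoń, Chmaj and Rostworowski [SBCR].

For smooth nonlinearities, such as integer powers $p\ge3$, exact tails without symmetry are now known, also on curved backgrounds. See Luk–Oh [LO], Looi–Xiong [LX] and Gajic–Kehrberger [GK].

For $F=-f$ and data of any size, Yang [Y, Theorem 1.1] proved
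$$|\phi|\le Cv^{-1}u^{-(\gamma-1)/2}\quad\text{if}\quad \tfrac{1+\sqrt{17}}2<p<5,\quad \max\{\tfrac4{p-1}-1,1\}<\gamma<\min\{p-1,2\}.\tag{2}$$
For $2<p\le(1+\sqrt{17})/2$ he proved a weaker upper bound. At $p=p_*$ and fixed $x$ it is about $t^{-0.92}$.

For $p\le p_*$ and $F=|\phi|^p$, small solutions blow up (John [Jo], Schaeffer [Sc]). Lindblad [L] found their scaling limit before blow-up when $p<p_*$. Defocusing solutions are global (Jörgens [Jö]). I know of no earlier result giving their tail or their sharp decay rate for any $2<p\le p_*$, even for small radial data.

### New results

Define the operator
$$Kc(\theta)=\int_{S^2}(1-\theta\cdot\omega)^{p-3}c(\omega)\,d\omega .$$

**Theorem A (the endpoint, no symmetry).** *Let $p=p_*$ and $F_0=-f$. The equation*
$$\partial_\tau\mathbf c=-f(K\mathbf c),\qquad \mathbf c(0)=c_0,\tag{3}$$
*has a unique solution in $C^1([0,\infty);L^2(S^2))$. For small $\varepsilon>0$, the solution $\phi$ with data $\varepsilon(\varphi_0,\varphi_1)$ is global, and*
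$$R=\phi-\varepsilon^p\,\mathcal T\big[\mathbf c(\varepsilon^{p(p-1)}\log u)\big]$$
*satisfies, for all $u\ge10$,*
$$\Big\|\sup_{v\ge u}vu^\beta|R|\Big\|_{p+1}+\sup_{v\ge u,\ \theta}u^{\sqrt2}|R|\le C\varepsilon^p\big(\varepsilon^{p-1}+u^{-\delta}\big).\tag{4}$$
*Here $C$ and $\delta>0$ do not depend on $\varepsilon$ or $u$. Moreover, $\sup_{v,\theta}u^{\sqrt2}|\phi|\to0$ as $u\to\infty$.*

Thus at the endpoint no nonzero tail of order $t^{1-p}$ survives, and (4) replaces (1) uniformly in time. In radial symmetry we also find the leading term for each fixed generic solution.

**Theorem B (universal tails at and below the endpoint).** *Let $F=-f$ and $12/5\le p\le p_*$. A sufficiently small open ball about $0$ in the space of radial data is a disjoint union $\mathcal U_+\cup\mathcal U_-\cup\mathcal Z$. The sets $\mathcal U_+$ and $\mathcal U_-=-\mathcal U_+$ are open, and $\mathcal Z$ is nowhere dense. The following hold as $u\to\infty$, uniformly in $v\ge u$.*

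1. *If $p=p_*$ and the data lie in $\mathcal U_\pm$, then*
$$\phi=\pm\frac{\Pi}{(\sqrt2\,\gamma_p\log u)^{1/\sqrt2}}\Big(1+O\Big(\frac{\log\log u}{\log u}\Big)\Big).$$
2. *If $p<p_*$ and the data lie in $\mathcal U_\pm$, then $\phi=\pm\Phi_p\,(1+O(u^{-\delta}))$ for some $\delta(p)>0$. Here $\Phi_p$ is a continuous weak solution in $\{r<t\}$ that depends only on $p$. It is homogeneous of degree $-2/(p-1)$, and $\Phi_p\asymp v^{-1}u^{-(3-p)/(p-1)}$.*
3. *If the data lie in $\mathcal Z$, then $|\phi|\le Cv^{-1}u^{-2\beta}$.*

*If $\pm c_0>0$, then $\varepsilon(\varphi_0,\varphi_1)\in\mathcal U_\pm$ for all small $\varepsilon>0$.*

So the sharp generic rate at fixed $x$ is $t^{-\sqrt2}(\log t)^{-1/\sqrt2}$ at the endpoint, and $t^{-2/(p-1)}$ for $12/5\le p<p_*$. The number $12/5$ comes from the proof and is not claimed to be optimal.

**Theorem C (above the endpoint, no symmetry).** *Let $p>p_*$ be real, and let $0<\delta<\min\{\beta,\ p\beta-1,\ k/(k+1)\}$.*

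*(a) Let $\phi$ be a global solution, of any size, with $|\phi|\le Cv^{-1}u^{-\nu}$ for some $\nu>(3-p)/(p-1)$. Then $\mathcal R=\lim_{v\to\infty}r\phi$ exists, and*
$$\phi=\mathcal T[c_\infty]+O(v^{-1}u^{-\beta-\delta})\quad(u\ge10),\qquad c_\infty(\omega)=\int_1^\infty F_0(\mathcal R(s,\omega))\,ds .$$
*This applies to all small data. By (2), it applies to all data when $F=-f$ and $(1+\sqrt{17})/2<p<5$.*

*(b) For data $\varepsilon(\varphi_0,\varphi_1)$ with $\varepsilon$ small, $c_\infty=\varepsilon^pc_0+O(\varepsilon^{2p-1})$, and for $u\ge10$,*
$$vu^\beta\big|\phi-\varepsilon^p\mathcal T[c_0]\big|\le C\varepsilon^p\big(\varepsilon^{p-1}+u^{-1}+\varepsilon^ku^{-k}\big).$$

Part (b) gives (1) for every $a>0$, with the improved exponent $\ell=\min\{p-1,k(1+a),a\}$. Part (a) is new for non-integer $p$.

**Credit for ideas.** The weighted sup-norm estimate below is John's [Jo]. Concentrating the source on the light cone is the idea of [L, S]. Lemma 3 combines the classical Knapp–Stein intertwining identity with the Stroock–Varopoulos inequality; we prove the versions we need. Theorem B parallels results of Gmira–Véron [GV] and Brezis–Peletier–Terman [BPT] on the heat equation with absorption. Their comparison principle is not available here.

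## 2. Preliminaries

All solutions considered will be bounded. We may therefore change $F$ away from their range and assume that (H) holds on all of $\mathbb R$.

Let $\Box^{-1}$ be the forward solution operator. It preserves positivity. For radial $G$ supported in $u\ge1$,
$$r\,\Box^{-1}G=\tfrac14\int_u^v\!\int_1^u(rG)(s,v')\,ds\,dv'.$$
Hence, for any $G$ supported in $u\ge1$,
$$|G|\le r^{-1}v^{1-p}m(u)\quad\Longrightarrow\quad vu^\beta|\Box^{-1}G|\le C\int_1^um(s)\,ds.\tag{5}$$

Write $\phi=\phi_L+\Box^{-1}(1_{t\ge2}F(\phi))$. For $t\ge 2$, the free wave $\phi_L$ is supported in $1\le u\le3$. If $v|\phi_L|\le C\varepsilon$ with $\varepsilon$ small, then (5) and a continuity argument in $t$ give
$$vu^\beta|\phi|\le C\varepsilon,\qquad vu^\beta|\phi-\phi_L|\le C\varepsilon^p.\tag{6}$$
This holds on $u\le10$ for every $p>2$. If $p>p_*$, it holds everywhere and $\phi$ is global, because $\int_1^\infty s^{-p\beta}ds<\infty$.

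### The Duhamel kernel

Put $\xi=u/v\in(0,1]$ and use the coordinates $(u,\xi,\theta)$. Null infinity is $\xi=0$. Let $|\cdot|_0$ and $|\cdot|_\delta$ denote the sup norm and the $C^\delta$ norm in the variable $\xi$ alone. For $1\le s<u$ and $\omega\in S^2$, set
$$\sigma=\frac su,\qquad \lambda=\frac{1-\theta\cdot\omega}2,\qquad \Lambda=\lambda+(1-\lambda)\xi,$$
$$D_1=1-\sigma+\lambda\sigma(1-\xi),\qquad D_2=\Lambda-\sigma\xi,\qquad \xi'=\sigma D_2/D_1,$$
$$J=2^{\beta-1}(1-\xi')^2D_1^{-\beta}D_2^{\beta-1},\qquad J_0=J|_{\sigma=0}=2^{\beta-1}\Lambda^{\beta-1}.$$
Under $d\omega$, the variable $\lambda$ is uniformly distributed on $[0,1]$. Define
$$\mathcal Pc(\xi,\theta)=\int J_0\,c(\omega)\,d\omega .$$
Since $t-x\cdot\omega=v\Lambda$, we have $\mathcal Pc=\frac12vu^\beta\mathcal T[c]$. Also $\mathcal Pc(0,\cdot)=Kc$.

**Lemma 1.** *(a) If $G=(2/v)^pg$ is continuous and supported in $u\ge1$, then*
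$$\tfrac12vu^\beta\,\Box^{-1}G=\int_1^u\!\!\int J\,g(s,\xi',\omega)\,d\omega\,ds .$$
*Moreover $\sigma\xi\le\xi'\le\sigma$ and $0\le\partial_\xi\xi'\le\sigma$.*

*(b) Let $0<\delta<b<1$ with $b\le\beta$, and put $w=(1-\sigma)^{-b}\lambda^{b-1}$. Then $J\le Cw$ and $|J|_\delta\le C\lambda^{-\delta}w$. For $\sigma\le\frac12$ we have $J=J_0(1+O(\sigma))$.*

*(c) For a function $g$ of $\xi$, put $\Theta=Jg(\xi')-J_0g(0)$. Then $|\Theta|\le C\sigma^\delta w|g|_\delta$, and $w$ may be replaced by $J_0$ when $\sigma\le\frac12$. If $\delta\le\frac12$, then also $|\Theta|_\delta\le C\sigma^\delta\lambda^{-\delta}w|g|_\delta$.*

*Proof.* (a) The point $(s+\rho,\rho\omega)$ lies on the backward light cone of $(t,x)$ exactly when
$$2\rho\,(t-s-x\cdot\omega)=(u-s)(v-s).$$
Integrating the fundamental solution $(2\pi)^{-1}\delta_0(t^2-|x|^2)1_{t>0}$ in $\rho$ gives
$$\Box^{-1}G=\int_1^u\!\!\int\frac{\rho^2G(s+\rho,\rho\omega)}{t-s-x\cdot\omega}\,d\omega\,ds .$$
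Here $t-s-x\cdot\omega=vD_2$. The source point has $v'=s+2\rho=uD_1/D_2$, so $s/v'=\xi'$ and $\rho=v'(1-\xi')/2$. Substitution gives the formula.

Direct computation gives
$$D_1-D_2=(1-\sigma)(1-\xi)(1-\lambda),\qquad D_1\ge1-\sigma,\qquad D_2\ge\lambda(1-\sigma\xi),$$
$$1-\xi'=\frac{(1-\sigma)(1-\sigma\xi)}{D_1},\qquad \partial_\xi\xi'=\frac{\sigma(1-\lambda)(1-\sigma)^2}{D_1^2}.$$
These imply the claims about $\xi'$.

(b) Since $D_2\le D_1$ and $b\le\beta$,
$$J\le C(1-\sigma\xi)^2D_1^{-b}D_2^{b-1}\le C(1-\sigma\xi)\,w .$$
Write $J=2^{\beta-1}(1-\sigma)^2(1-\sigma\xi)^2D_1^{-2-\beta}D_2^{\beta-1}$. This shows that $|\partial_\xi\log J|\le C/(\lambda(1-\sigma\xi))$, so $|\partial_\xi J|\le Cw/\lambda$. Interpolation gives the Hölder bound. For $\sigma\le\frac12$ we have $D_1\ge\frac12$ and $|\partial_\sigma D_2|=\xi\le2D_2$. Hence $|\partial_\sigma\log J|\le C$ there.

(c) By (b) and its proof, $|J-J_0|\le C\sigma w$ and $|\partial_\xi(J-J_0)|\le Cw/\lambda$. Thus $|J-J_0|_\delta\le C\sigma^{1-\delta}\lambda^{-\delta}w$. By (a), $|g(\xi')-g(0)|_\delta\le2\sigma^\delta|g|_\delta$. Now use $\Theta=(J-J_0)g(0)+J\,(g(\xi')-g(0))$. ∎

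### Decomposition of the solution

Take a smooth function $\chi(t)\in[0,1]$ with $\chi=0$ for $t\le2$ and $\chi=1$ for $t\ge3$. Then $\Box(\chi\phi)=F(\chi\phi)+H$, where $H\in C^1$ is supported in $1\le u\le v\le5$. For data $\varepsilon(\varphi_0,\varphi_1)$, local theory gives $\|H\|_{C^1}\le C\varepsilon$. Put
$$z=\tfrac12vu^\beta\chi\phi,\qquad g=(v/2)^pF(\chi\phi).$$
By Lemma 1,
$$z=z_H+\int_1^u\!\!\int Jg(s,\xi',\omega)\,d\omega\,ds,\tag{7}$$
where $|z_H|_\delta\le C\|H\|_{C^1}$. Since $v'\ge u$, we have $z_H=0$ for $u\ge5$.

**Lemma 2.** *Let $0<\delta<\beta$ and $\delta\le k/(k+1)$. If $|z|\le Mu$, then*
$$|g|_\delta\le C_M\,u^{-p\beta}|z|_0^{p-1}|z|_\delta.\tag{8}$$
*Suppose that $|z|\le M$ for $u\le U$, where $U=\infty$ is allowed if $p>p_*$. Then $|z|_\delta\le C_{M,U}\|H\|_{C^1}$ for $u\le U$.*

*Proof.* We have $g=\mathcal G(u,\xi,z)$ with $\mathcal G=(u/(2\xi))^pF(2\xi u^{-1-\beta}z)$. By (H),
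$$|\partial_z\mathcal G|\le Cu^{-p\beta}|z|^{p-1},\qquad |\xi\partial_\xi\mathcal G|\le Cu^{-p\beta}|z|^p,$$
$$|\mathcal G-u^{-p\beta}F_0(z)|\le C_Mu^{-p\beta}|z|^p\xi^k .$$
For $\xi_1<\xi_2$ we have $\min\{(\xi_2-\xi_1)/\xi_1,\ \xi_2^k\}\le C(\xi_2-\xi_1)^{k/(k+1)}$. This proves (8).

Now replace the denominator in the Hölder seminorm by $(|\xi_1-\xi_2|+\iota)^\delta$, with $\iota>0$. Let $m(u)<\infty$ be the supremum over $\theta$ of the resulting norm of $z$. Estimate (8) holds for this norm too, and composition with the contraction $\xi\mapsto\xi'$ does not increase it. So (7) gives
$$m(u)\le C\|H\|_{C^1}+C\int_1^u(1-s/u)^{-b}s^{-p\beta}m(s)\,ds .$$
Choose $q<\infty$ whose conjugate exponent satisfies $bq'<1$. Hölder's inequality gives
$$m(u)^q\le C\|H\|_{C^1}^q+C\int_1^us^{-p\beta}m(s)^q\,ds .$$
Apply Gronwall's inequality and let $\iota\to0$. ∎

In the situation of Lemma 2, $z$ extends continuously to $\xi=0$. The radiation field is $\mathcal R=u^{-\beta}z|_{\xi=0}$, and $g|_{\xi=0}=F_0(\mathcal R)$. Hence
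$$z=\mathcal Pc+e,\qquad c(u,\omega)=\int_1^uF_0(\mathcal R(s,\omega))\,ds,\qquad e=z_H+\int_1^u\!\!\int\Theta\,d\omega\,ds,\tag{9}$$
where $\Theta$ is formed from $g(s,\cdot,\omega)$.

## 3. Proof of Theorem C

(a) The function $m(u)=\sup_{v,\theta}vu^\beta|\phi|$ is locally bounded. By (5),
$$m(u)\le C+C\int_1^us^{-\beta-\nu(p-1)}m(s)\,ds .$$
Since $\beta+\nu(p-1)>1$, Gronwall's inequality shows that $m$ is bounded. By Lemma 2, $|g|_\delta\le Cu^{-p\beta}$. Then (9) and Lemma 1(c) give, for $u\ge10$,
$$|z-\mathcal Pc_\infty|\le C\int_1^u\sigma^\delta(1-\sigma)^{-b}s^{-p\beta}ds+C\int_u^\infty s^{-p\beta}ds\le Cu^{-\delta}.$$
For small data the hypothesis holds with $\nu=\beta$, by (6). In Yang's range it holds with $\nu=(\gamma-1)/2$.

(b) Kirchhoff's formula gives Friedlander's estimate $\frac v2\phi_L=\varepsilon h+O(\varepsilon/v)$. By (6), $\mathcal R=\varepsilon h+O(\varepsilon^pu^{-\beta})$. This gives the formula for $c_\infty$.

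Let $u\ge10$ in (7), so that $v'\ge u\ge10$. For $s\ge3$, (6) gives $|g|\le C\varepsilon^{p^2}s^{-p\beta}$, and $p^2\ge2p-1$. For $s\le3$ we have $J=J_0(1+O(1/u))$ and
$$g(s,\xi',\omega)=\varepsilon^pF_0(h(s,\omega))+O\big(\varepsilon^p(\varepsilon^{p-1}+u^{-1}+\varepsilon^ku^{-k})\big).$$
Integration proves the claim. ∎

## 4. Proof of Theorem A

In this section $\beta=1/p=\sqrt2-1$. Take $b=\beta$ and put
$$\delta=\min\Big\{\tfrac1{10}\big(1-\tfrac2p\big),\ \tfrac k{k+1}\Big\},\qquad \|z\|_*=\big\|\,|z|_\delta\big\|_{2p}.$$
Since $(1.1-\beta)\frac{2p}{p+1}=(2.1-\sqrt2)\sqrt2<1$, we have
$$\lambda^{\beta-1.1}\in L^{2p/(p+1)}(d\omega).\tag{10}$$
By Young's inequality, convolution with this kernel maps $L^2(S^2)$ to $L^{2p}(S^2)$.

### Dissipation on the sphere

**Lemma 3.** *Let $c\in L^2(S^2)$ and $a=Kc$. Then $\|a\|_{2p}\le C\|c\|_2$, and:*

*(a) $\big\|\,|\mathcal Pc|_0\big\|_q\le C_q\|a\|_q$ for $1<q\le2p$, and $\xi|\mathcal Pc|\le\|a\|_1$;*

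*(b) $\|\mathcal Pc\|_*^p\le C\|a\|_{2p}^2\|c\|_2^{p-2}$;*

*(c) $\|a\|_{p+1}^2\le C\langle c,a\rangle$ and $\|a\|_{2p}^{p+1}\le C\langle c,f(a)\rangle$.*

*Proof.* The first claim follows from (10).

(a) Let $X$ be a future timelike vector and $Y$ a future null vector. Using the Minkowski product of signature $(+,-,-,-)$, we have
$$\int\big(X\cdot(1,\omega)\big)^{-1-\beta}\big(Y\cdot(1,\omega)\big)^{\beta-1}d\omega=\frac{2^{\beta-1}}\beta(X\cdot X)^{-\beta}(X\cdot Y)^{\beta-1}.$$
Indeed, the integrand is homogeneous of degree $-2$ in the null vector $(1,\omega)$, so the integral is Lorentz invariant. In the rest frame of $X$ the identity is elementary.

Take $X=\frac12(1+\xi,(1-\xi)\theta)$ and $Y=(1,\omega')$, and integrate against $c(\omega')$. This gives
$$\mathcal Pc(\xi,\theta)=\beta\xi^\beta\int\Lambda^{-1-\beta}a(\omega)\,d\omega\qquad(\xi>0).\tag{11}$$
The kernel decreases in $\lambda$, is at most $1/\xi$, and has mass $m_\xi=(1-\xi^\beta)/(1-\xi)\le1$. So $|\mathcal Pc|_0$ is bounded by the Hardy–Littlewood maximal function of $a$, and (a) follows.

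(b) Lemma 1(b) at $\sigma=0$ and (10) give $\big\|\,|\mathcal Pc|_{1/10}\big\|_{2p}\le C\|c\|_2$. Combine this with (a) and the interpolation inequality $|\cdot|_\delta\le C|\cdot|_0^{2/p}|\cdot|_{1/10}^{1-2/p}$.

(c) The function $\xi^{-\beta}(a-\mathcal Pc(\xi,\cdot))$ is the convolution of $c$ with $2^{\beta-1}\xi^{-\beta}(\lambda^{\beta-1}-\Lambda^{\beta-1})\ge0$. As $\xi\to0$, the mass $\gamma_p\xi^{-\beta}(1-m_\xi)$ of this kernel tends to $\gamma_p$. Away from $\lambda=0$ the kernel tends to zero uniformly. So the convolution tends to $\gamma_pc$ in $L^2$.

Let $\Gamma=a$ or $\Gamma=f(a)$. Both lie in $L^2$. Pair the convolution with $\Gamma$, use (11), and symmetrize. Monotone convergence gives
$$\gamma_p\langle c,\Gamma\rangle=\langle a,\Gamma\rangle+\frac\beta2\iint\frac{(a(\theta)-a(\omega))(\Gamma(\theta)-\Gamma(\omega))}{\lambda^{1+\beta}}\,d\theta\,d\omega .$$
Here $\lambda=|\theta-\omega|^2/4$. For $\Gamma=a$ the right side is therefore comparable to $\|a\|_{H^\beta}^2$. The Sobolev embedding $H^\beta(S^2)\subset L^{2/(1-\beta)}=L^{p+1}$ proves the first inequality.

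For $\Gamma=f(a)$, Cauchy–Schwarz gives
$$(a_1-a_2)(f(a_1)-f(a_2))\ge\frac{4p}{(p+1)^2}\Big(|a_1|^{\frac{p+1}2}-|a_2|^{\frac{p+1}2}\Big)^2 .$$
Apply the same embedding to $|a|^{(p+1)/2}$. This yields $\|a\|_{(p+1)^2/2}^{p+1}\le C\langle c,f(a)\rangle$, and $(p+1)^2/2\ge2p$. ∎

The map $c\mapsto f(Kc)$ is Lipschitz on bounded subsets of $L^2$. By (c), $\|\mathbf c\|_2$ does not increase along (3). So (3) has a unique global solution.

### The wave equation

Near $0$ we have $zF(z)\le0$. Modify $F$ outside a small neighbourhood of $0$ so that this holds everywhere and $F=-f$ for $|z|\ge1$. Jörgens' theorem [Jö] on defocusing nonlinearities of growth $p<5$ gives a global $C^2$ solution. We will see that it is $O(\varepsilon)$, so it also solves the original equation.

Put $\eta=\varepsilon^p$, $\tau=\log u$ and $\tau_0=\log10$. With the notation (9), let
$$a=Kc,\qquad A=\|a\|_{2p},\qquad Y=\|c\|_2,\qquad E=\|e\|_*,\qquad Z=\|z\|_* .$$
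By (6) and Lemma 2, $|z|_\delta\le C\varepsilon$ for $u\le10$, and
$$c(\tau_0)=\eta c_0+O(\eta\,\varepsilon^{p-1}).\tag{12}$$
Fix $L\ge1$, independent of $\varepsilon$, with $Y(\tau_0)\le L\eta$. Let $U\in[10,\infty]$ be maximal such that
$$|z|\le u\ \text{ for }1\le u\le U,\qquad Y\le2L\eta\ \text{ for }10\le u\le U .$$
In Steps 1 and 2 we work on a finite interval $[\tau_0,\tau_1]$ with $\tau_1\le\log U$. All norms are bounded there, by Lemma 2. The constants do not depend on $\tau_1$.

**Step 1: the remainder.** Let $\kappa(\tau)=e^{-\delta\tau}(1-e^{-\tau})^{-\beta}\in L^1(0,\infty)$. By Lemma 1(c), (8) and (10),
$$E(\tau)\le C\int_0^\tau\kappa(\tau-\tau')Z(\tau')^p\,d\tau' .$$
Using Lemma 3(b), we get
$$E(\tau)\le C\eta e^{-\delta\tau}+C\int_{\tau_0}^\tau\kappa(\tau-\tau')\big(\eta^{p-2}A^2+E^p\big)\,d\tau'.\tag{13}$$
The right side is continuous in $\tau$, and $A\le C\eta$. A continuity argument gives $E\le C\eta$. Consequently
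$$Z\le C\eta,\qquad E\le C\eta\,(e^{-\delta\tau}+\eta^{p-1}).\tag{14}$$

Put $q=(p+1)/2$ and $\mathcal D=\int_{\tau_0}^{\tau_1}A^{p+1}d\tau$. Apply Young's convolution inequality to (13), and absorb the term $E^p\le C\eta^{p-1}E$. This gives
$$\|E\|_{L^q(\tau_0,\tau_1)}\le C\eta+C\eta^{p-2}\mathcal D^{1/q}.\tag{15}$$

**Step 2: the dissipation absorbs the error.** Since $p\beta=1$, (9) gives
$$\partial_\tau c=-f(a+e|_{\xi=0})=-f(a)+\mathcal E,\qquad \|\mathcal E\|_2\le C(A^{p-1}E+E^p).$$
Use Hölder's inequality, the bound $E^p\le C\eta^{p-q}E^q$, and (15). We obtain
$$\int_{\tau_0}^{\tau_1}\|\mathcal E\|_2\,d\tau\le C\big(\eta\,\mathcal D^{1-1/q}+\eta^{p-2}\mathcal D+\eta^p\big).\tag{16}$$
Pair the equation with $c$ and use Lemma 3(c). For some constant $c_1>0$,
$$Y(\tau_1)^2+2c_1\mathcal D\le L^2\eta^2+C\big(\eta^2\mathcal D^{1-1/q}+\eta^{p-1}\mathcal D+\eta^{p+1}\big).$$
Now $C\eta^2\mathcal D^{1-1/q}\le\frac{c_1}2\mathcal D+C\eta^{p+1}$. So for small $\varepsilon$,
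$$Y(\tau_1)^2+c_1\mathcal D\le2L^2\eta^2.\tag{17}$$
Since $p(p-1)=p+1$, we have $\eta^{2(1-1/q)}=\varepsilon^2$. Thus (16) becomes
$$\int_{\tau_0}^{\tau_1}\|\mathcal E\|_2\,d\tau\le C\eta\,\varepsilon^2.\tag{18}$$

**Step 3: $U=\infty$.** On $[1,U]$ we have $Z\le C\varepsilon$ and $|z|\le u$. By (10) and Hölder's inequality in $\omega$, the part of the integral in (7) with $s\le U$ is at most
$$C\int_1^{\min(u,U)}(1-s/u)^{-\beta}Z^{p-1}\,ds\le C\varepsilon^{p-1}u .$$
So $|z|\le C\varepsilon u$ for $u\le U$.

Suppose $U<\infty$. Let $M_T$ be the supremum of $|z|/u$ over $\{u\le U+\iota,\ t\le T\}$. Then
$$M_T\le C\varepsilon+C_U\,\iota^{1-\beta}M_T^p .$$
For small $\iota>0$, continuity in $T$ gives $M_T\le1$ for all $T$. So Lemma 2 applies up to $U+\iota$, and $Y$ is continuous there. By (17), this contradicts the maximality of $U$. Hence $U=\infty$ and $|\phi|\le C\varepsilon$.

**Step 4: comparison with the flow.** The function $\tilde c(\tau)=\eta\,\mathbf c(\eta^{p-1}\tau)$ solves $\partial_\tau\tilde c=-f(\tilde a)$, where $\tilde a=K\tilde c$. Put $d=c-\tilde c$. Since $\tilde c(\tau_0)=\eta c_0+O(\eta^p)$ in $L^2$, (12) gives $\|d(\tau_0)\|_2\le C\eta\varepsilon^{p-1}$. By the monotonicity of $f$ and Lemma 3(c),
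$$\tfrac12\partial_\tau\langle d,Kd\rangle=-\langle f(a)-f(\tilde a),a-\tilde a\rangle+\langle\mathcal E,Kd\rangle\le C\|\mathcal E\|_2\langle d,Kd\rangle^{1/2}.$$
With (18), this gives for all $\tau\ge\tau_0$
$$\|Kd\|_{p+1}\le C\langle d,Kd\rangle^{1/2}\le C\eta\,\varepsilon^{p-1}.\tag{19}$$
Now $\frac12vu^\beta R=\mathcal Pd+e$. So Lemma 3(a), (14) and (19) bound the first term in (4).

**Step 5: pointwise bounds.** Put $n(\tau)=\sup_{\xi,\theta}\xi|z|$. We estimate $\xi\Theta$, using $\xi J_0\le1$.

- For $\sigma\le\frac12$, Lemma 1(c) gives $\xi|\Theta|\le C\sigma^\delta|g|_\delta$.
- For $\sigma\ge\frac12$ we have $\xi\le2\xi'$. Hence $\xi|\Theta|\le|g|_0+Cws^{-1}|z|_0^{p-1}n(\log s)$.

Integrating and using (10), we get for $\tau\ge\tau_0$
$$\sup_{\xi,\theta}\xi|e|\le C\eta e^{-\delta\tau}+C\int_{\tau_0}^\tau\kappa(\tau-\tau')Z^{p-1}(Z+n)\,d\tau',\qquad n\le A+\sup_{\xi,\theta}\xi|e|.\tag{20}$$
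Since $Z\le C\eta$, absorption gives $n\le C\eta$. Then $\xi|e|\le C\eta(e^{-\delta\tau}+\eta^{p-1})$. As
$$\tfrac12u^{\sqrt2}|R|=\xi|\mathcal Pd+e|\le\|Kd\|_1+\xi|e|,$$
the proof of (4) is complete.

Finally, $A$ is Lipschitz in $\tau$, because $\|\partial_\tau c\|_2\le Z^p$. By (17), $A^{p+1}$ is integrable. So $A\to0$. Taking upper limits in (13) gives $E\to0$. Then $Z\to0$ by Lemma 3(b), and $n\to0$ by (20). ∎

## 5. Proof of Theorem B

Notation introduced in this section is local to it. For radial data, $r\phi_L=h(u)-h(v)$, where
$$h(2+x)=-\tfrac x2\varphi_0(|x|)+\tfrac12\int_{|x|}^\infty y\,\varphi_1(y)\,dy .$$
The function $h$ is $C^3$ and supported in $[1,3]$. Estimate (6) holds on $u\le10$ with $\varepsilon=\|h'\|_\infty$, which is small. Put
$$\mu=\frac{1-p\beta}{(p-1)\beta}.$$
For $12/5\le p\le p_*$ we have $0\le\mu\le1/14$, and $\mu=0$ exactly when $p=p_*$.

### Step 1: an exact transport equation

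Let $\psi=r\phi$ and $q=\beta^{-1}v^{1+\beta}\partial_v\psi$. The equation reads $4\partial_u\partial_v\psi=-rf(\phi)$. So for $v\ge3$,
$$q(u,v)=-\frac{v^{p-1}}{4\beta}\int_1^u(rf(\phi))(s,v)\,ds=-\gamma_p\int_1^u(1-s/v)^{1-p}f(\psi(s,v))\,ds.\tag{21}$$
For $u\ge3$, introduce
$$\tau=\beta\log u,\qquad y=(u/v)^\beta\in(0,1],\qquad Q=(\gamma_p/\beta)^{1/(p-1)}e^{\mu\tau}q,$$
$$Z(\tau,y)=\frac1{1-y}\int_y^1Q(\tau,y')\,dy' .$$
Since $\psi(u,u)=0$, we have $\psi=u^{-\beta}\int_y^1q\,dy'$. Therefore
$$\phi=(\beta/\gamma_p)^{1/(p-1)}u^{-\mu\beta}\,\Pi\,Z.\tag{22}$$
Differentiating (21) at fixed $v$ gives
$$(\partial_\tau+y\partial_y)Q=\mu Q-W(y)f(Z),\qquad W(y)=\frac{(1-y)^p}{(1-y^{1/\beta})^{p-1}}.\tag{23}$$
Since $\beta<1$, we have $1-py\le(1-y)^p\le W\le1-y$.

### Step 2: the phase space

Let $X$ be the space of functions $Q(y)=c+yB(y)$ with $B\in C[0,1]$. Put
$$N=\|B\|_\infty,\qquad N_-=\|\min(B,0)\|_\infty,\qquad a=Z(0),\qquad \|Q\|_X=|c|+N .$$
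Averaging gives
$$-\tfrac{1+y}2N_-\le Z(y)-c\le\tfrac{1+y}2N.\tag{24}$$
Also $Z(y)-a=y\big(Z(y)-y^{-1}\int_0^yQ\big)$, so $|Z(y)-a|\le y(\frac12+y)N$. Since $(1-y)(\frac12+y)\le\frac9{16}$,
$$y^{-1}W(y)\,|Z(y)-a|\le\tfrac9{16}N.\tag{25}$$

The dilations $Q(y)\mapsto Q(e^{-\tau}y)$ form a strongly continuous semigroup on $X$. The map $Q\mapsto Wf(Z)$ is Lipschitz on bounded subsets of $X$ and is $O(\|Q\|_X^p)$. So the Duhamel form of (23) is locally well posed in $X$, and solutions continue as long as they stay bounded.

We check the initial value at $\tau_0=\beta\log3$. By (6) and (21), $q=O(\varepsilon^p)$ for $u\le3\le v$. Hence $\psi$, and then $q$, converge as $v\to\infty$, uniformly in $u\le3$. For $v\ge6$,
$$v^{1+\beta}\partial_vq(3,v)=-\gamma_p\int_1^3\Big[\beta(1-s/v)^{1-p}f'(\psi)\,q+O(v^{\beta-1})f(\psi)\Big]ds .$$
This is $O(\varepsilon^p)$ and converges as $v\to\infty$. So $Q(\tau_0)$ is $C^1$ near $y=0$, and
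$$\|Q(\tau_0)\|_X\le C\varepsilon^p .$$

By (5) and Gronwall's inequality, $v\phi$ on $\{u\le3\}$ depends continuously on the data in the sup norm. The same formulas then show that $Q(\tau_0)\in X$ depends continuously on the data. The $X$-valued solution agrees with the function $Q$ of Step 1, by Gronwall's inequality on each triangle $3\le u\le v\le V$.

Equation (23) is equivalent to
$$c'=\mu c-f(a),\qquad(\partial_\tau+y\partial_y)B=(\mu-1)B+S,$$
where
$$S=\frac{1-W}yf(a)-\frac Wy\big(f(Z)-f(a)\big).\tag{26}$$
Let $D^+$ denote the upper right derivative. Integration along characteristics gives
$$D^+N\le(\mu-1)N+\|S\|_\infty,\qquad D^+N_-\le(\mu-1)N_-\ \text{ as long as }S\ge0.\tag{27}$$

### Step 3: an invariant region

For $c>0$ put $n=c^{p-1}$ and $\zeta=a/c$. We claim that the open set
$$\mathcal K=\Big\{c>0,\quad n<\tfrac3{40},\quad N<\tfrac25c,\quad N_-<\tfrac1{100}c\Big\}$$
is forward invariant.

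In $\mathcal K$, (24) gives $0.99c\le Z\le1.4c$ and $0.995\le\zeta\le1.2$. Since $2.4\le p<2.42$,
$$0.987<\zeta^p<1.555,\quad 0.99<\zeta^{p-1}<1.3,\quad 1.4^{p-1}<1.62,\quad 1.4^{p-2}<1.16.\tag{28}$$
The first term of (26) lies between $0.987c^p$ and $1.56\,p\,c^p$. By (25), the second has modulus at most
$$\tfrac9{16}\cdot\tfrac25\cdot2.42\cdot1.62\,c^p<0.89c^p .$$
So $S\ge0$. We have $c'/c=\mu-n\zeta^p$ and $1.56(2.42+0.4)+0.89<5.29$. Together with (27), these give
$$(1/n)'=(p-1)(\zeta^p-\mu/n),\tag{29}$$
$$D^+(N/c)\le-N/c+5.29\,n,\qquad D^+(N_-/c)\le-(1-1.56\,n)N_-/c.\tag{30}$$

By (29), $1/n$ grows at most linearly, so $c$ stays positive. Also $1/n$ increases when it is near $40/3$, because $40\mu/3<0.96$. Since $5.29\cdot\frac3{40}<\frac25$, the ratio $N/c$ cannot reach $\frac25$. Finally, $N_-/c$ does not increase. This proves the claim.

### Step 4: the trichotomy

As long as $|c|\le200N$, (25) and (26) give $\|S\|_\infty\le CN^p$. By (27) and smallness,
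$$\|Q(\tau)\|_X\le C\varepsilon^pe^{(\mu-1)\tau}\tag{31}$$
on the initial interval where $|c|\le200N$. If this interval is $[\tau_0,\infty)$, then (22) and (6) give
$$|\phi|\le C\varepsilon\,v^{-1}u^{-2\beta}.\tag{32}$$
Otherwise $200N<|c|\le C\varepsilon^p$ at some time. At that time $Q\in\mathcal K$ or $-Q\in\mathcal K$.

Let $\mathcal U_\pm$ be the set of data for which $\pm Q$ enters $\mathcal K$, and let $\mathcal Z$ consist of the remaining data. The sets $\mathcal U_\pm$ are disjoint by Step 3, and open by continuous dependence. Data in $\mathcal Z$ satisfy (31) and (32) for all time. This proves assertion 3.

Consider data $\varepsilon(\varphi_0,\varphi_1)$ with a fixed profile satisfying $c_0\ne0$. By (21), $c(\tau_0)$ is a fixed positive multiple of $\varepsilon^pc_0+O(\varepsilon^{2p-1})$. The linear part of (23) reduces $N/|c|$ at least by the factor $e^{-(\tau-\tau_0)}$. On a fixed time interval, the nonlinear correction is $O(\varepsilon^{p^2})$ in $X$. So for small $\varepsilon$, the function $(\operatorname{sign}c_0)\,Q$ enters $\mathcal K$.

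By symmetry, in Steps 5 and 6 we may assume that $Q\in\mathcal K$.

### Step 5: the case $p=p_*$

Here $\mu=0$, so (29) gives $1/n\asymp\tau$ for large $\tau$. Then (30) gives $N/c=O(1/\tau)$. By (24), $\zeta=1+O(1/\tau)$ and $Z=c\,(1+O(1/\tau))$. Returning to (29), we find
$$1/n=(p-1)\tau+O(\log\tau).$$
Substituting in (22) proves assertion 1.

### Step 6: the case $p<p_*$

Now $\mu>0$. By (28) and (29), every trajectory in $\mathcal K$ eventually satisfies $0.98\le\mu/n\le1.56$. From then on,
$$n\le1.03\mu,\qquad \tfrac32\mu\le f'(a)=p\,n\,\zeta^{p-1}\le\tfrac{10}3\mu.\tag{33}$$

Take two trajectories $Q_1,Q_2$ in this regime. Put
$$d=c_1-c_2,\qquad\alpha=a_1-a_2,\qquad M=\|B_1-B_2\|_\infty .$$
Then $|\alpha-d|\le M/2$. By (33), $f(a_1)-f(a_2)=\mu m\alpha$ for some $m=m(\tau)\in[\frac32,\frac{10}3]$. Thus
$$d'=\mu(d-m\alpha).$$

The first terms of $S_1$ and $S_2$ in (26) differ by at most $p\mu m|\alpha|$. For the second terms, apply the mean value theorem to $(a,E)\mapsto f(a+E)-f(a)$ between the points $(a_i,Z_i-a_i)$. Let $\bar c=\max(c_1,c_2)$. By (25), (28) and (33), the second terms differ by at most
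$$\tfrac9{16}\,p(1.4\bar c)^{p-1}M+\tfrac9{16}\cdot\tfrac25\bar c\cdot p(p-1)(1.4\bar c)^{p-2}|\alpha|\le3\mu M+\mu|\alpha| .$$
Since $1\ge14\mu$, it follows that
$$D^+M\le\mu\big(-10M+(pm+1)|\alpha|\big).$$

On $[\frac32,\frac{10}3]$ we have
$$(2.42m+1)^2\le30m,\qquad(38-10m)^2\le32\big(19-\tfrac32m\big).\tag{34}$$
By convexity, both inequalities follow from their values at the two endpoints. The first gives
$$D^+(M^2/2)\le\mu\Big(-5M^2+\tfrac1{20}(pm+1)^2\alpha^2\Big)\le\mu\big(-5M^2+\tfrac32m\alpha^2\big).$$
Let $\mathcal L=5d^2+M^2/2$. Using $5M^2\ge M^2/4+19(\alpha-d)^2$, we get
$$\mu^{-1}D^+\mathcal L\le-d^2-\tfrac14M^2-\Big[8d^2-(38-10m)\,d\alpha+\big(19-\tfrac32m\big)\alpha^2\Big].$$
The bracket is nonnegative by the second inequality in (34). Hence
$$D^+\mathcal L\le-\mu\mathcal L/5 .$$

Apply this to $Q(\tau)$ and $Q(\tau+T)$. Since $\mathcal K$ is bounded, the resulting estimate is uniform in $T\ge0$. So $Q(\tau)=Q_*+O(e^{-\mu\tau/10})$ in $X$ for some $Q_*$. Applying it to two different trajectories shows that $Q_*$ depends only on $p$.

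The corresponding average $Z_*$ satisfies $Z_*\ge0.99(\mu/1.56)^{1/(p-1)}>0$. Define $\Phi_p$ by (22) with $Z=Z_*$. Then $\phi=\Phi_p\,(1+O(u^{-\mu\beta/10}))$. The stated homogeneity and size follow from $\beta(1+\mu)=(3-p)/(p-1)$.

Finally, the solutions $\ell^{2/(p-1)}\phi(\ell t,\ell x)$ converge to $\Phi_p$ locally uniformly in $\{r<t\}$ as $\ell\to\infty$. So $\Phi_p$ is a weak solution. This proves assertion 2.

### Step 7: $\mathcal Z$ is nowhere dense

For data in $\mathcal Z$, (31) gives $q(u,\infty)\to0$ as $u\to\infty$. By (21), the radiation field $\mathcal R=\psi(\cdot,\infty)$ then satisfies
$$\int_1^\infty f(\mathcal R)\,ds=0.\tag{35}$$

The set $\mathcal Z$ is relatively closed. Suppose it has an interior point. We may take this point to have $h\ne0$. Let $j\in C_c^\infty(1,3)$ with $0\le j\le1$. The free wave $\phi_j=(j(u)-j(v))/r$ has smooth radial data supported in the unit ball. Add $\iota$ times these data, and call the resulting solution $\phi^\iota$. For small $\iota>0$, both $\phi$ and $\phi^\iota$ satisfy (32) and (35).

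The function $w=\phi^\iota-\phi-\iota\phi_j$ has zero data, and
$$|\Box w|\le C\varepsilon^{p-1}v^{1-p}u^{-2\beta(p-1)}\big(|w|+\iota\,r^{-1}1_{u\le3}\big).$$
Since $\beta(2p-1)>1$, estimate (5) and Gronwall's inequality give $vu^\beta|w|\le C\iota\varepsilon^{p-1}$, with $C$ independent of $j$. Therefore
$$\mathcal R^\iota-\mathcal R=\iota\big(j+O(\varepsilon^{p-1}s^{-\beta})\big).$$
Subtract the two identities (35), divide by $\iota$, and let $\iota\to0$. Using (32), we get
$$\int f'(\mathcal R)\,j\,ds\le C\varepsilon^{2p-2}.$$
On $[1,3]$ we have $\mathcal R=h+O(\varepsilon^p)$. Letting $j\uparrow1$ gives
$$\int|h|^{p-1}ds\le C\varepsilon^{2p-2}.\tag{36}$$

On the other hand, put $h_0=\|h\|_\infty$. Since $\|h'''\|_\infty\le C$, the Landau–Kolmogorov inequality gives $\varepsilon\le Ch_0^{2/3}$. Also $|h|\ge h_0/2$ on an interval of length $h_0/\varepsilon$. Hence
$$\int|h|^{p-1}ds\ge C^{-1}h_0^p/\varepsilon\ge C^{-1}\varepsilon^{3p/2-1}.$$
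Since $p>2$, we have $3p/2-1<2p-2$. This contradicts (36) when the ball of data is small enough. ∎

## References

- [BPT] H. Brezis, L. A. Peletier, D. Terman, *A very singular solution of the heat equation with absorption*, Arch. Rational Mech. Anal. 95 (1986).
- [GK] D. Gajic, L. Kehrberger, *Linear and nonlinear late-time tails on dynamical black hole spacetimes via time integrals*, arXiv:2511.23242.
- [GV] A. Gmira, L. Véron, *Large time behaviour of the solutions of a semilinear parabolic equation in $\mathbb R^N$*, J. Differential Equations 53 (1984).
- [Jo] F. John, *Blow-up of solutions of nonlinear wave equations in three space dimensions*, Manuscripta Math. 28 (1979).
- [Jö] K. Jörgens, *Das Anfangswertproblem im Großen für eine Klasse nichtlinearer Wellengleichungen*, Math. Z. 77 (1961).
- [L] H. Lindblad, *Blow-up for solutions of $\Box u=|u|^p$ with small initial data*, Comm. Partial Differential Equations 15 (1990).
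- [LO] J. Luk, S.-J. Oh, *Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions*, arXiv:2404.02220.
- [LX] S. Looi, H. Xiong, *Asymptotic expansions for semilinear waves on asymptotically flat spacetimes*, arXiv:2407.08997.
- [S] N. Szpak, *Asymptotics from scaling for nonlinear wave equations*, arXiv preprint, July 2009.
- [SBCR] N. Szpak, P. Bizoń, T. Chmaj, A. Rostworowski, *Linear and nonlinear tails II: exact decay rates in spherical symmetry*, arXiv:0712.0493.
- [Sc] J. Schaeffer, *The equation $u_{tt}-\Delta u=|u|^p$ for the critical value of $p$*, Proc. Roy. Soc. Edinburgh Sect. A 101 (1985).
- [Y] S. Yang, *Pointwise decay for semilinear wave equations in $\mathbb R^{1+3}$*, arXiv:1908.00607.
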